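# The Time Complexity of Byzantine Agreement Against a Full-Information Adversary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Byzantine agreement against an adaptive adversary that sees the entire state of the system. In asynchronous networks with a small constant fraction of faults, the best known bounds were $\tilde O(n^{5/2})$ and $\Omega(n)$. We show that the answer depends on how time is measured, and we determine it for two measures. The optimal expected latency, in units of the longest message delay, is $\tilde\Theta(n)$. The optimal expected number of asynchronous rounds is $\Theta(n^2)$. In synchronous networks with $t<n/3$ faults, we show that the optimal expected number of rounds is $\Theta(1+t^2/n)$. So at linear resilience, classical randomness improves on deterministic synchronous protocols by at most a constant factor, while quantum communication improves on them by a factor $\Theta(n)$.

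## 1. Introduction

### 1.1 Model

There are $n$ processes with input bits, joined by authenticated point-to-point channels. In each step a process may receive messages, draw coins with finitely many outcomes, send messages, and decide irrevocably.

The adversary is computationally unbounded. It sees every state, and every coin as soon as it is drawn. It may corrupt up to $t<n/3$ processes at any time. A process is *honest* if it is never corrupted. An execution *succeeds* if all honest processes decide the same bit (agreement), and this bit is their input whenever their inputs are equal (validity).

In a **synchronous** round, the processes draw coins and prepare messages. The adversary may then corrupt processes and replace the messages of corrupted ones. All messages are then delivered.

In the **asynchronous** model the adversary schedules steps and deliveries in any order. Honest processes take infinitely many steps, and messages between them are eventually delivered. We use two measures of the time until all honest processes decide.

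* **Latency**, as in [HPZ]. Processes start at time 0, computation is instantaneous, and messages between honest processes take at most one time unit.
* **Rounds.** A round ends as soon as every honest process has taken a step in it and has received, from at least $n-t$ honest processes, everything they sent it before the round began. This is the cost of one "send, then wait for $n-t$" exchange.

One time unit can contain many rounds.

### 1.2 Previous results

*Asynchronous networks.* The protocols of Ben-Or [Be] and Bracha [Br] take exponential time when $t=\Theta(n)$. King and Saia [KS] achieved $\tilde O(n^{5/2})$ for $t<n/400$ with exponential local computation. They achieved $O(n^3)$ with polynomial computation for $t$ up to about $n/10^9$. Huang, Pettie and Zhu [HPZ] achieved $\tilde O(n^4)$ for $t<n/(3+\varepsilon)$ and $\tilde O(n^{12})$ for $t<n/3$. The best lower bound is $\Omega(n)$, due to Attiya and Censor [AC], who build on Aspnes [As] and count layers of steps. Efron [Ef] recently noted that this gap remains open.

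*Synchronous networks.* Deterministic protocols take $t+1$ rounds [LSP]. Bar-Joseph and Ben-Or [BB] proved a randomized lower bound of $\Omega(t/\sqrt{n\log n})$. Efron [Ef] improved it to $\Omega(t^2/(n\log n))$. Dufoulon and Pandurangan [DP] gave a protocol with $O(\lceil t^2/n\rceil\log n)$ rounds.

These classical bounds are the benchmark for quantum protocols against the same adversary [BH, HKO].

### 1.3 New results

**Theorem 1.** There is a constant $c>0$ such that, for $t\le cn$, there are asynchronous protocols that never violate agreement or validity and have, respectively,

* (a) expected latency $O(n\log^3 n)$;
* (b) an expected number of rounds $O(n^2)$.

**Theorem 2.** Suppose an asynchronous protocol succeeds within $R\ge1$ rounds with probability at least $1/2$, for every input and adversary. Then $R\ge 10^{-7}\,t^4/n^2$.

**Theorem 3.** Under the same hypothesis, a synchronous protocol has $R\ge 10^{-4}\,t^2/n$. Conversely, $O(1+t^2/n)$ expected rounds suffice for every $t<n/3$.

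By Markov's inequality, the lower bounds also hold for expected time. Running an asynchronous protocol with unit delays turns Theorem 3 into a latency lower bound. For $t=\lfloor cn\rfloor$ we obtain the following.

| Measure | Previous bounds | This paper |
|---|---|---|
| Asynchronous latency | $\tilde\Omega(n)$, $\tilde O(n^{5/2})$ | $\Omega(n)$, $O(n\log^3n)$ |
| Asynchronous rounds | $\Omega(n)$ | $\Theta(n^2)$ |
| Synchronous rounds | $\Omega(n/\log n)$, $O(n)$ | $\Theta(n)$ |

Ben-Or and Hassidim [BH] give a synchronous quantum protocol with $O(1)$ expected rounds for $t<n/3$. By Theorem 3, its speedup over the best classical protocol is $\Theta(1+t^2/n)$.

The $O(t/\log n)$ bound of Chor and Coan [CC] is quoted for the present adversary in [DP, Ef]. Theorem 3 shows that it cannot hold there. Chor and Coan's adversary does not see the current round's coins. An adversary that does see them can overturn a majority vote of $\Theta(\log n)$ processes with $O(\sqrt{\log n})$ expected corruptions.

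**Limitations.** Like the fastest protocol of [KS], our asynchronous protocols use exponential local computation. The constant $c$ is small and unoptimized. Protocol (a) uses a fixed table of polynomial size, whose existence we prove probabilistically. We do not know whether Theorem 1 extends to $t$ near $n/3$.

## 2. The asynchronous protocols

We use Ben-Or's voting framework [Be] with a common coin given by the sign of a sum of random flips. As in [KS], each process blacklists senders whose flips look fraudulent. There are two new ingredients.

The first makes each coin fast. The scheduler can hide one flip of every process, so with equal weights each process must flip $\Omega(n)$ times. We use very unequal weights and reassign them in every phase. The heavy processes finish the coin quickly unless they are corrupted, and no small set is heavy too often. (Weighted voting was used for shared-memory consensus in [AW].)

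The second reduces the number of coins to $\tilde O(n)$. We blacklist online, at all scales at once. The rule adapts filtering from robust statistics [DKK+], of which [KDXL] studies an online version.

We may assume $t=\lfloor cn\rfloor\ge1$, so $n\ge1/c$ is large. An integer constant $A\ge9$ will be fixed later. The letters $C$ and $C_1$ denote absolute constants, independent of $A$ and $c$. The value of $C$ may change from line to line.

### 2.1 Levels and weights

Phases are grouped into *epochs* of $N$ phases. The two protocols differ only in these parameters:

* Protocol (a): $L=\lfloor\log_2n\rfloor-1$, $N=n\lceil\ln n\rceil^3$, $\lambda=\ln n$.
* Protocol (b): $L=0$, $N=n$, $\lambda=0$.

Phase $j$ of each epoch uses a fixed partition of the processes into *levels* $0,\dots,L$. Level $\ell<L$ has size $k_\ell=2^\ell$. Level $L$ holds the remaining $k_L\ge n/2$ processes. Note that $k_\ell\le 8k_{\ell-1}$. Level $\ell$ has *quota* and *weight*
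$$m_\ell=Ak_\ell(\ell+1)^3,\qquad w_\ell=(k_\ell m_\ell)^{-1/2}.$$
The total weight is $h=\sum_\ell k_\ell w_\ell\le3/\sqrt A\le1$.

For a set $S$ of processes, let $\varphi_j(S)$ be the largest fraction of a level of phase $j$ that lies in $S$. For an interval $J\subseteq[N]$, put $\Phi(J,S)=\sum_{j\in J}\varphi_j(S)$. In protocol (b), $\Phi(J,S)=|J||S|/n$.

**Lemma 4.** The partitions for protocol (a) can be chosen so that:

1. $\Phi(J,S)\le C\big(|J|\sqrt{|S|/n}+|S|\ln n\big)$ for all $J$ and $S$.
2. For every set $B$ with $|B|\le t$, we have $\sum_{j\le N}m_{\ell(j,B)}=O(N)$. Here $\ell(j,B)$ is the lowest level of phase $j$ with at least half its members outside $B$.

*Proof.* Choose the partitions independently and uniformly.

(1) Let $\mu=|S|/n$. The fraction of level $\ell$ in $S$ has mean $\mu$ and variance at most $\mu/k_\ell$. Hence
$$\mathbb E\varphi_j(S)\le\mu+\Big(\sum_\ell\mu/k_\ell\Big)^{1/2}\le3\sqrt\mu.$$
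Since $e^x\le1+2x$ on $[0,1]$, we get $\Pr[\Phi(J,S)>6|J|\sqrt\mu+x]\le e^{-x}$. Take $x=C|S|\ln n$. A union bound over $J$ and $S$ leaves failure probability at most $1/4$.

(2) Level $L$ always qualifies, so $\ell=\ell(j,B)$ is defined. If $\ell=r\ge1$, most of level $r-1$ lies in $B$. This has probability at most $(2\sqrt c)^{k_{r-1}}\le e^{-2k_r}$ when $c$ is small. Put $\xi_j=k_\ell(\ell+1)^3/(L+1)^3\le k_\ell$. Then
$$\mathbb Ee^{\xi_j}\le1+\mathbb E[\xi_je^{\xi_j}]\le1+C/(L+1)^3.$$
So $\sum_j\xi_j\le CN/(L+1)^3+n$ except with probability $e^{-n}$. Take a union bound over the at most $2^n$ sets $B$, and multiply by $A(L+1)^3$. ∎

Define
$$G(a,k)=(a+k)(k/n)^{1/4}+\sqrt{ak\lambda}+k\lambda.$$
As a function of $k$, this is a nonnegative combination of powers with exponents at least $1/4$. Therefore
$$\sum_{k\le K}G(a,k)/k\le4G(a,K).\tag{1}$$

### 2.2 The protocol

Each process holds a bit $v$, initially its input. It also holds a *trusted set* $W$, which it resets to $[n]$ at the start of each epoch. "Broadcast" means send to everyone. Messages that arrive early are buffered. Phase $j$ has four parts.

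**1. Vote.** Broadcast $v$, wait for $n-t$ votes, and let $u$ be the number of ones among them. Decide 1 if $u\ge0.8n$, and decide 0 if $u\le0.2n$. Keep participating after deciding.

**2. Coin.** Run the following rules concurrently.

* *Flip.* A process at level $\ell$ draws a fair sign and broadcasts it with a serial number. Once $2n/3$ processes acknowledge it, the process makes its next flip, up to $m_\ell$ flips. This rule stays active even after the process moves on.
* *Record.* Until it closes, a process records and acknowledges flips one at a time. It takes each sender's flips in serial order, up to the sender's quota. Its *progress* $\pi_\ell$ is the largest $a$ such that it has recorded at least $a$ flips from each of at least half the members of level $\ell$. For $\ell<L$, it postpones recording a flip numbered $a$ until $\pi_\ell\ge a-1$.
* *Close.* A process closes as soon as $\sum_\ell\pi_\ell/m_\ell\ge1$, or it has received $t+1$ reports. It then broadcasts a *report*. For each sender, the report lists the sum of the recorded flips times the sender's weight.
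* *Read.* On receiving $n-t$ reports, let $Z_{ji}$ be the median of their entries for sender $i$, and go to part 3.

**3. Filter.** Look for an interval $J\subseteq[j]$, signs $\sigma\in\{\pm1\}^J$, and a set $S\subseteq W$ of odd size $2k-1$ such that
$$\sum_{j'\in J}\sigma_{j'}Z_{j'i}>C_1\,G(|J|,k)/k\quad\text{for every }i\in S.$$
Here $C_1$ is the constant of Lemma 6 below. While such a set exists, remove it from $W$. Call the resulting trusted set $W_j$, and put $\hat Y_j=\sum_{i\in W_j}Z_{ji}$.

**4. Update.** Broadcast 1 if $\hat Y_j>0$, and 0 otherwise. The *coin* is the majority of the first $n-t$ bits received. Set $v=1$ if $u>0.6n$, set $v=0$ if $u<0.4n$, and otherwise set $v$ to the coin.

The values $Z$, $W$ and $\hat Y$ are local. Processes need not agree on them.

**Safety.** Any two sets of $n-t$ votes share at least $n-3t$ honest senders, so their counts $u$ differ by at most $2t$. Thus if an honest process decides $b$, all honest processes end that phase with $v=b$. If they all begin a phase with $v=b$, they all decide $b$ and keep it. This proves agreement and validity.

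**The target of a phase.** Consider the first process to finish the vote of phase $j$ while uncorrupted. The *target* is 1 if its count is at least $n/2$, and 0 otherwise. Put $\beta_j=+1$ or $-1$ accordingly. Since $2t\le0.1n$, no honest process is forced by its count to the opposite bit. So if every honest coin equals the target, all honest processes end the phase with the same bit. The target is fixed before any uncorrupted process flips in phase $j$.

### 2.3 One coin

Let $B$ be the set of processes that are ever corrupted. Call a flip *genuine* if its author was uncorrupted when making it. Let $X_{ji}$ be the weighted sum of the genuine flips of $i$ in phase $j$, over the whole execution. Put $Y_j=\sum_iX_{ji}$. Let $V_j(S)$ be the sum of the squared weights of the genuine phase-$j$ flips made by members of $S$.

**Lemma 5.** The following hold in every execution.

1. At every honest process and for every honest $i$, $|Z_{ji}-X_{ji}|$ is at most the weight of $i$.
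2. $V_j(S)\le6\varphi_j(S)$ for every $S$.
3. If $\varphi_j(B)\le1/4$, then $V_j([n])\ge1/4$.
4. Once all honest processes have begun phase $j$, they all finish it within $O(m_{\ell(j,B)})$ time units, and within $O(m_L)$ rounds.

*Proof.* (1) At least $2n/3-t$ honest processes recorded all the flips of $i$ except possibly the last. Their reports are within one weight of $X_{ji}$. The other reports number at most $n/3+t<(n-t)/2$. So the median is also within one weight.

(2) Let $a_\ell$ be the largest number of genuine flips made by a member of level $\ell$. If $\ell<L$ and $a_\ell\ge2$, a flip numbered $a_\ell-1$ was recorded by at least $n/2$ honest processes. Each of them had $\pi_\ell\ge a_\ell-2$.

Every honest process has $\sum_\ell\pi_\ell/m_\ell\le2$ at all times, because it records one flip at a time. Summing over the honest processes gives $\sum_{\ell<L}(a_\ell-2)/m_\ell\le4$. Also $a_L\le m_L$ and $\sum_{\ell<L}2/m_\ell\le1$. Hence $\sum_\ell a_\ell/m_\ell\le6$, and
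$$V_j(S)\le\sum_\ell\varphi_j(S)\,k_\ell\,a_\ell\,w_\ell^2\le6\varphi_j(S).$$

(3) The first honest process to close has not received $t+1$ reports, so it has $\sum_\ell\pi_\ell/m_\ell\ge1$. At least $k_\ell/4$ honest members of level $\ell$ have made $\pi_\ell$ flips each. They contribute at least $\pi_\ell/(4m_\ell)$ to $V_j([n])$.

(4) Parts 1 and 4 of the phase take $O(1)$ in either measure. Once $2t+1$ honest processes have closed, everyone closes and reads within $O(1)$ in either measure. So it suffices to bound how long a set $H$ of at least $n-3t$ honest processes can all remain open.

*Latency.* Let $\ell=\ell(j,B)$, and start the clock when all honest processes have entered part 2. We claim that by time $2a-1$, all of $H$ has recorded flip $a$ of every honest member of level $\ell$. Indeed, this gives $\pi_\ell\ge a$ throughout $H$, and the acknowledgements arrive by time $2a$, so the claim follows by induction. By time $2m_\ell$ the members of $H$ have therefore closed.

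*Rounds.* In one round, each member of $H$ misses at most $t$ senders. So all but $4t$ honest senders are heard by all but $n/4$ members of $H$. If such a sender is at level $L$, then by the end of the next round its current flip has at least $3n/4-4t\ge2n/3$ acknowledgements.

After $2m_L$ pairs of rounds, at most $8t$ honest members of level $L$ are therefore short of their quota. One round later, each member of $H$ has recorded the full quota from all but $10t\le k_L/2$ members of that level, and closes. ∎

### 2.4 The filter

Fix an epoch, and condition on any history that precedes its first genuine flip. List its genuine flips in the order they are made. Each is a fair sign whose author, phase and weight are determined beforehand.

Let $M$ be a sum of these signs with coefficients determined beforehand, and let $V$ be the sum of the squared coefficients. The usual exponential supermartingale gives $\mathbb Ee^{\theta M-\theta^2V/2}\le1$. So if $V\le\nu$ always, then
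$$\Pr[M\ge x]\le e^{-x^2/(2\nu)}.\tag{2}$$

For a matrix $D$, write $F_D(J,S)=\sum_{j\in J}\big|\sum_{i\in S}D_{ji}\big|$.

**Lemma 6.** There is an absolute constant $C_1$ such that, with probability at least $1-1/n$, the following hold for all intervals $J$ and sets $S$.

* $F_X(J,S)\le C_1G(|J|,|S|)$.
* If $S\cap B=\emptyset$, then $F_Z(J,S)\le C_1G(|J|,|S|)$ at every honest process.

*Proof.* Put $a=|J|$, $k=|S|\ge1$ and $\psi=k\ln(en/k)\ge\ln(en)$. For fixed signs $\sigma$, apply (2) to $\sum_{j\in J}\sigma_j\sum_{i\in S}X_{ji}$. By Lemma 5(2) we may take $\nu=6\Phi(J,S)$. There are $2^a$ sign vectors, at most $e^\psi$ sets of size $k$, and polynomially many pairs $(J,k)$. By a union bound, with probability at least $1-1/n$,
$$F_X(J,S)\le C\sqrt{\Phi(J,S)(a+\psi)}\quad\text{for all }J,S.$$

If $S\cap B=\emptyset$, Lemma 5(1) gives $F_Z\le F_X+h\Phi$. Since $\Phi\le a$, we have $h\Phi\le\sqrt{\Phi a}$. So the same bound holds for $F_Z$ with a larger constant.

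It remains to check that $\sqrt{\Phi(a+\psi)}\le CG(a,k)$. In protocol (b), the left side is at most $\sqrt{k/n}\,(a+\psi)\le C(a+k)(k/n)^{1/4}$. In protocol (a), Lemma 4(1) bounds it by
$$C\sqrt{(a\sqrt{k/n}+k\lambda)(a+k\lambda)}\le C\big(a(k/n)^{1/4}+\sqrt{2ak\lambda}+k\lambda\big).\qquad∎$$

**Lemma 7.** On the event of Lemma 6, every honest process has
$$\sum_{j\le N}|\hat Y_j-Y_j|\le(Cc^{1/4}+h)N.$$

*Proof.* A removed set of size $2k-1$ has at most $k-1$ honest members, since $k$ honest members would contradict Lemma 6. So at most $t$ honest senders are removed during the epoch.

Next fix $J\subseteq[j]$ and signs $\sigma$, and give each $i\in W_j$ the score $\sum_{j'\in J}\sigma_{j'}Z_{j'i}$. The filter has stopped, so the $r$-th largest score is at most $C_1G(|J|,k)/k$, where $k=\lceil r/2\rceil$. Sum over $r$, apply (1), and maximize over $\sigma$. This gives
$$F_Z(J,S)\le8C_1G(|J|,|S|)\quad\text{whenever }J\subseteq[j]\text{ and }S\subseteq W_j.\tag{3}$$

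Now decompose the error as
$$\hat Y_j-Y_j=\sum_{i\in B\cap W_j}Z_{ji}-\sum_{i\in B\cup W_j^c}X_{ji}+\sum_{i\in W_j\setminus B}(Z_{ji}-X_{ji}).$$
The last sum has absolute value at most $h$. Each of the first two has the form $\sum_{i\in S_j}D_{ji}$, where $(S_j)$ is a monotone sequence of sets of size at most $K=2t$. By (3) and Lemma 6, in both cases $F_D(J,S)\le8C_1G(|J|,|S|)$ whenever $S\subseteq S_j$ for all $j\in J$.

Order the processes so that every $S_j$ is a prefix. Split each prefix into blocks according to the binary expansion of its length. For a power of two $b$, the block of positions $(2qb,(2q+1)b]$ is used exactly when $\lfloor|S_j|/b\rfloor=2q+1$. By monotonicity, this happens on an interval of phases.

There are at most $K/b$ blocks of size $b$, and their intervals are disjoint. By Cauchy–Schwarz, their total contribution to $\sum_j|\sum_{i\in S_j}D_{ji}|$ is at most
$$8C_1\Big((N+K)(b/n)^{1/4}+\sqrt{NK\lambda}+K\lambda\Big).$$

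Now sum over the powers of two $b\le K$. The first term is geometric and sums to at most $Cc^{1/4}N$. The other two terms vanish in protocol (b). In protocol (a) they sum to at most $C\sqrt c\,N$, because $K\le2cn$ and $N\ge n\ln^3n$. ∎

### 2.5 Proof of Theorem 1

Let $Y=\beta_jY_j$, where $j$ is a uniformly random phase of the epoch. Each target is fixed before the flips of its phase, so $\mathbb EY=0$. By (2) and Lemma 5(2), $\mathbb EY^4\le C$.

The number of phases with $\varphi_j(B)>1/4$ is at most $4\Phi([N],B)$. For small $c$ this is at most $N/2$, using Lemma 4(1) in protocol (a). So Lemma 5(3) gives $\mathbb EY^2=\mathbb EV_j([n])\ge1/8$.

By Hölder's inequality,
$$\mathbb E\max(Y,0)=\tfrac12\mathbb E|Y|\ge\tfrac12(\mathbb EY^2)^{3/2}(\mathbb EY^4)^{-1/2}.$$
The Paley–Zygmund inequality now gives an absolute constant $\rho>0$ with $\Pr[Y\ge\rho]\ge\rho$.

Call phase $j$ *lucky* if $\beta_jY_j\ge\rho$. The expected number of lucky phases is at least $\rho N$. So with probability at least $\rho/2$ there are at least $\rho N/2$ of them. With probability at least $\rho/2-1/n\ge\rho/4$, the event of Lemma 6 holds as well. Assume that both events occur.

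Suppose that in a lucky phase some honest coin differs from the target. Then at least $(n-t)/2-t\ge n/4$ honest processes broadcast the wrong bit in part 4, and each of them has $|\hat Y_j-Y_j|\ge\rho$. If this happened in every lucky phase, the total error over all honest processes would be at least $\rho^2nN/8$.

Choose $A$ large and $c$ small so that $Cc^{1/4}+3/\sqrt A<\rho^2/8$. Then this total would contradict Lemma 7. So in some phase every honest coin equals the target, and the honest processes end the epoch with the same bit.

Epochs can overlap in time, so we need some care to repeat this argument. Call an epoch *final* if the first uncorrupted process to finish the next epoch's first vote has $u\ge0.8n$ or $u\le0.2n$. Then:

* an epoch that ends with all honest bits equal is final;
* after a final epoch, all honest processes decide within two phases;
* whether an epoch is final is determined before the next epoch's first genuine flip.

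So each epoch is final with probability at least $\rho/4$, given that the earlier ones were not. The expected number of epochs is therefore $O(1)$.

By Lemmas 4(2) and 5(4), an epoch of protocol (a) always has latency $O(N)=O(n\log^3n)$. An epoch of protocol (b) always takes $O(Nm_0)=O(n^2)$ rounds. ∎

## 3. Imposing a distribution on the coins

Both lower bounds use the next lemma. Its corollary is Efron's forcing lemma [Ef], which builds on [HK]. Section 5 needs the finer bound for each individual process, so we give a direct proof.

Consider a finite sequence of draws $z_1,z_2,\dots$, each with finitely many outcomes and a fixed *owner* in $\{0,\dots,n\}$. Given the past, draw $k$ has honest law $P_k$. The adversary makes the draws of owner 0 and of corrupted owners. For an uncorrupted owner, the adversary sees a sample from $P_k$. It either keeps the sample, or corrupts the owner and replaces it.

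**Lemma 8.** Let $Q$ be a law on the sequence, with conditional laws $Q_k\ll P_k$. Put
$$K_i=\sum_{k\text{ owned by }i}\mathbb E_Q\,\mathrm{KL}(Q_k\|P_k).$$
There is an adversary under which the sequence has law exactly $Q$, and each $i\ge1$ is corrupted with probability at most $4\sqrt{K_i}$.

*Proof.* Set $Q_k=P_k$ on histories of $Q$-probability zero. Let $\Lambda_i$ be the product of the ratios $Q_k(z_k)/P_k(z_k)$ over the draws of $i$ so far. Let $M_i$ be its running minimum, including the initial value 1.

For owner 0, the adversary samples from $Q_k$. At a draw of $i\ge1$, let $\Lambda_i'(z)$ and $M_i'(z)$ denote the new values if the outcome is $z$.

* If $i$ is uncorrupted, keep its sample $z$ with probability $M_i'(z)/M_i$, and otherwise corrupt $i$.
* If $i$ is corrupted, whether just now or earlier, sample $z$ with probability proportional to $P_k(z)(\Lambda_i'(z)-M_i'(z))$.

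We claim that a history $\mathbf z$ with uncorrupted set $H$ has probability
$$P(\mathbf z)\,\Lambda_0\prod_{i\in H}M_i\prod_{i\in[n]\setminus H}(\Lambda_i-M_i).$$
This follows by induction. In the factor of the current owner, keeping $z$ has weight $P_k(z)M_i'(z)$. The total weight sent to resampling is
$$(\Lambda_i-M_i)+\Big(M_i-\sum_zP_k(z)M_i'(z)\Big)=\sum_zP_k(z)\big(\Lambda_i'(z)-M_i'(z)\big),$$
which is exactly the normalizing constant. This proves the claim, and summing over $H$ gives $Q(\mathbf z)$.

Let $P^i$ be the law that uses $P_k$ at the draws of $i$ and $Q_k$ elsewhere. By the claim, $i$ is corrupted with probability $\mathbb E_{P^i}[1-M_i]$. Also $Q=\Lambda_iP^i$, so $\mathrm{KL}(Q\|P^i)=K_i$.

Let $E_u$ be the event that the final value of $M_i$ is below $1-u$. Stopping when $\Lambda_i$ first falls below $1-u$ shows that $Q(E_u)\le(1-u)P^i(E_u)$. The standard Hellinger bound gives
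$$K_i\ge\sum_{\mathbf z}\Big(\sqrt{P^i(\mathbf z)}-\sqrt{Q(\mathbf z)}\Big)^2\ge\Big(\sqrt{P^i(E_u)}-\sqrt{Q(E_u)}\Big)^2\ge\frac{u^2}4P^i(E_u).$$
Hence $\mathbb E_{P^i}[1-M_i]\le\int_0^\infty\min(1,4K_i/u^2)\,du=4\sqrt{K_i}$. ∎

**Corollary 9.** An event $E$ of probability $p>0$ can be forced with at most $4\sqrt{n\ln(1/p)}$ corruptions in expectation.

*Proof.* Take $Q=P(\cdot\mid E)$. The chain rule gives $\sum_iK_i\le\ln(1/p)$. Apply Cauchy–Schwarz. ∎

## 4. The asynchronous lower bound

We show that scheduling alone prevents success for $R$ rounds with probability $\exp(-O(Rn/t^2))$. We then force that event. The main step is to construct a notion of valency that no single process can change by more than $O(1/t)$.

Theorem 2 is trivial for $t<56$. So put $s=\lfloor t/8\rfloor\ge7$, and note that $s\ge t/16$.

### 4.1 Layers and values

We schedule the execution in *layers*. A *move* assigns to each process $i$ a set $D_i$ of at most $s$ senders to ignore. In that layer, $i$ takes one step. It receives all outstanding messages sent to it in earlier layers by processes outside $D_i$. A move is *uniform* if all the sets $D_i$ are equal.

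If at most $t/2$ processes are corrupted, then by induction round $r$ ends no later than layer $r$. After layer $R$, our adversaries stop corrupting and continue with any fair schedule.

We include in each local state the messages the process has sent, and how far it has read from each sender. A *configuration* after $r$ layers is any tuple of local states, **whether or not they are consistent with each other**. Formally, the initial local states are the two inputs. The local states after $r+1$ layers are all those obtainable by one move from a configuration after $r$ layers. All these sets are finite.

Let $d$ denote Hamming distance between configurations. Given a configuration and a move, the next configuration has a product distribution. If two product distributions differ in $k$ factors, the expectations of a $1/s$-Lipschitz function under them differ by at most $k/s$.

Let $n_b(x)$ be the number of processes that have decided $b$ in $x$. Define
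$$V_R(x)=\frac12+\frac{n_1(x)-n_0(x)}{2(n-2t)},\quad\text{truncated to }[0,1].$$
If $n-t$ processes have decided $b$, then $V_R(x)=b$. For $r<R$, let $e_r(x,a)$ be the expectation of $V_{r+1}$ after move $a$ from $x$. Define
$$U_r(x)=\max_{a\text{ uniform}}e_r(x,a),\qquad V_r(x)=\min_y\big(U_r(y)+d(x,y)/s\big).$$
Every $V_r$ takes values in $[0,1]$ and is $1/s$-Lipschitz.

**Lemma 10.** For every $r<R$ and every $x$, there are uniform moves $a^-$ and $a^+$ with
$$e_r(x,a^-)\le V_r(x)\le e_r(x,a^+).$$

*Proof.* The move $a^+$ exists because $V_r\le U_r$.

For $a^-$, let $y$ attain the minimum that defines $V_r(x)$, and let $D$ be the set on which $x$ and $y$ differ. Then $|D|\le sV_r(x)\le s$. Let $a^-$ be the move in which everyone ignores $D$. A process outside $D$ has the same state in $x$ and $y$, and it receives the same messages. So the two next distributions differ only in the factors in $D$. Hence
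$$e_r(x,a^-)\le e_r(y,a^-)+|D|/s\le U_r(y)+|D|/s=V_r(x).\qquad∎$$

**Lemma 11.** Some input vector $x$ has $|V_0(x)-1/2|\le1/(2s)$.

*Proof.* Since $V_0$ is $1/s$-Lipschitz, it suffices to show $V_0(\mathbf 0)\le1/2\le V_0(\mathbf 1)$.

From $\mathbf 0$, always play $a^+$. Then $V_0(\mathbf 0)\le\mathbb EV_R$. This is at most $1/2$, because with probability at least $1/2$ everyone decides 0.

From $x_0=\mathbf 1$, run the following experiment. At time $r$, replace $x_r$ by a minimizer $y_r$ in the definition of $V_r(x_r)$. Stop if $\sum_{r'\le r}d(x_{r'},y_{r'})\ge s$. Otherwise obtain $x_{r+1}$ from $y_r$ by the uniform move that ignores every process whose state has ever been replaced. Each such step satisfies
$$V_r(x_r)\ge d(x_r,y_r)/s+\mathbb E[V_{r+1}(x_{r+1})\mid\text{past}].$$
So $V_r(x_r)+\sum_{r'<r}d(x_{r'},y_{r'})/s$ is a nonnegative supermartingale, and it is at least 1 if the experiment stops. Therefore
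$$V_0(\mathbf 1)\ge\Pr[\text{the experiment stops, or }V_R(x_R)=1].$$

Until the experiment stops, the unreplaced processes see a real execution on input $\mathbf 1$ in which fewer than $s$ processes crash. By the hypothesis on the protocol, the last probability is at least $1/2$. ∎

### 4.2 Keeping the value away from 0 and 1

**Lemma 12.** Let $\zeta_0,\dots,\zeta_T$ be a martingale in $[-1,1]$, with $\zeta_0$ fixed and increments of absolute value at most $\gamma\le1/3$. Then
$$\Pr[|\zeta_T|<1]\ge(1-\zeta_0^2)^2(1-5\gamma^2)^T.$$

*Proof.* Let $f(y)=(1-y^2)^2$. Expanding gives
$$f(y+x)=f(y)+f'(y)x+x^2\big[(2y+x)^2-2(1-y^2)\big].$$
Let $|x|\le\gamma$. If $3/4\le|y|\le1$, the bracket is at least $1-7/8>0$. If $|y|<3/4$, then $1-y^2>7/16$, so the bracket is at least $-5f(y)$. Hence $\mathbb Ef(\zeta_{k+1})\ge(1-5\gamma^2)\,\mathbb Ef(\zeta_k)$. Finally, $f\le1$ on $[-1,1]$ and $f(\pm1)=0$. ∎

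*Proof of Theorem 2.* Start from the input of Lemma 11. At a configuration $x$, interpolate between the moves $a^-$ and $a^+$ of Lemma 10 by switching one receiver at a time. Consecutive moves have values $e_r(x,\cdot)$ within $1/s$ of each other. So the scheduler can randomize between two consecutive moves to make the expected next value exactly $V_r(x)$.

In each layer, reveal the scheduler's choice first, and then the coins of the $n$ processes one at a time. The conditional expectation of $V_R$ is a martingale with $R(n+1)$ increments. Each has absolute value at most $1/s$, by the Lipschitz property. Rescale the martingale to $[-1,1]$ and apply Lemma 12 with $\gamma=2/s$:
$$\Pr[0<V_R<1]\ge(1-20/s^2)^{R(n+1)+1}\ge e^{-80Rn/s^2}.$$

Force this event by Corollary 9, with the scheduler as owner 0. When the adversary replaces a process's coins, it withholds the messages just produced and sends those prescribed by the new coins. The expected number of corruptions is at most
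$$4\sqrt{80}\;n\sqrt R/s\le576\,n\sqrt R/t.$$

If $R<10^{-7}t^4/n^2$, this is less than $t/4$. Abandon the attack if it would exceed $t/2$ corruptions. By Markov's inequality, it completes with probability greater than $1/2$. In that case $0<V_R<1$, so no $n-t$ processes have decided the same bit by layer $R$. This contradicts the hypothesis. ∎

**Remark (message chains).** Suppose the protocol is error-free, acts only at startup or on receiving a message, and sends each message to everyone. Then the attack also produces a causal chain of $R$ messages between honest processes.

To see this, let $H_r$ be the set of honest processes that nobody ignores in layer $r$ or $r+1$. Then $|H_r|\ge n-t/2-4s\ge n-t$. The forced execution is also a possible fault-free execution, so it has no conflicting decisions. Since $0<V_R<1$, more than $2t$ processes are undecided, and one of them lies in $H_r$. Some member of $H_r$ must send a message in layer $r$, since otherwise crashing all processes outside $H_r$ would cause a deadlock. Everyone receives that message in layer $r+1$. These messages form the chain.

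## 5. The synchronous bound

Efron's argument [Ef] spends $O(\log n)$ relative entropy per round to keep the outcome open. We reduce the effective cost to a constant. To do so, we choose the coins from a well-spread distribution on the boundary between the two outcomes.

### 5.1 A well-spread distribution on the boundary

Let $(\Omega,P)$ be a finite product probability space with $n$ coordinates and full support. Let $f:\Omega\to\{\pm1\}$. The *boundary* $\partial f$ is the set of points at which changing one coordinate can change $f$.

**Lemma 13.** Suppose $f$ takes each value with probability at least $1/4$. Then there is a distribution $Q$ on $\partial f$ with the following property for every $\varepsilon\in(0,1]$. If $I\subseteq[n]$ omits each coordinate independently with probability $\varepsilon$, then the marginals on $I$ satisfy
$$\mathbb E_I\,\mathrm{KL}(Q_I\|P_I)\le\ln\frac{8}{3\varepsilon}.$$

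*Proof.* Let $E_i$ average over coordinate $i$, and put $\Delta=\sum_i(\mathrm{Id}-E_i)$. Then
$$\langle g,\Delta g\rangle=\tfrac12\sum_i\mathbb E\big(g(\omega)-g(\omega^{(i)})\big)^2,$$
where $\omega^{(i)}$ is $\omega$ with coordinate $i$ resampled. The Efron–Stein inequality says that $\operatorname{Var}g\le\langle g,\Delta g\rangle$.

Let $g$ minimize $\langle g,(\mathrm{Id}+\Delta)g\rangle$ subject to $g\ge1$ on $\partial f$, and let $\kappa$ be the minimum. Truncating to $[0,1]$ does not increase the objective. So we may take $0\le g\le1$, with $g=1$ on $\partial f$.

We first bound $\kappa$ from below. The function $f(1-g)$ vanishes at both ends of any edge along which $f$ changes. So along every edge it changes by the same absolute amount as $g$. Writing $f=f(1-g)+fg$, we get
$$\sqrt{3/4}\le\sqrt{\operatorname{Var}f}\le\sqrt{\langle g,\Delta g\rangle}+\|g\|_2\le\sqrt{2\kappa}.$$
Thus $\kappa\ge3/8$.

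By first-order optimality, $w=(\mathrm{Id}+\Delta)g/\kappa$ is nonnegative and vanishes off $\partial f$. Also $\mathbb Ew=\langle w,g\rangle=1$. Let $Q$ have density $w$ with respect to $P$.

Take the orthogonal (Hoeffding) decomposition $w=\sum_{T\subseteq[n]}w_T$. It satisfies $\Delta w_T=|T|w_T$, so
$$\sum_T\frac{\|w_T\|_2^2}{1+|T|}=\langle w,(\mathrm{Id}+\Delta)^{-1}w\rangle=\frac1\kappa\le\frac83.$$
The density of $Q_I$ is $\sum_{T\subseteq I}w_T$. Jensen's inequality gives $\mathrm{KL}(Q_I\|P_I)\le\ln\sum_{T\subseteq I}\|w_T\|_2^2$. Finally,
$$\Pr[T\subseteq I]=(1-\varepsilon)^{|T|}\le\frac1{\varepsilon(1+|T|)}.$$
A second application of Jensen's inequality completes the proof. ∎

### 5.2 The lower bound in Theorem 3

Suppose $1\le R<10^{-4}t^2/n$. In particular $n$ is large and $2R+1\le t/2$. As in Section 4, configurations are arbitrary tuples of local states.

Colour a configuration after round $R$ with $+1$ if more than $n/2$ processes have decided 1, and with $-1$ otherwise. Give each earlier configuration the more likely colour of its successor under a fault-free round, breaking ties arbitrarily.

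**The initial colours.** From any input, the fault-free execution keeps its initial colour through round $R$ with probability at least $2^{-R}$. By Corollary 9, this can be forced with at most $4\sqrt{nR}<t/25$ expected corruptions. So input $\mathbf 1$ has colour $+1$ and input $\mathbf 0$ has colour $-1$. Otherwise the protocol could be made to fail with probability greater than $1/2$.

A *critical pair* consists of two configurations of opposite colours that differ at a single process. We have just shown that there is a critical pair of inputs. The adversary will maintain a critical pair that agrees with the real state of every uncorrupted process.

**One round.** Let the current pair differ at $q$, and corrupt $q$. Treat a fair choice between the two states of $q$ as part of its coins. The coins of the round then form a product space. The colour $f(\omega)$ of the next configuration takes each value with probability at least $1/4$.

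Suppose $\omega$ is drawn from the distribution of Lemma 13. Choose, by a fixed rule, a point $\omega'$ that differs from $\omega$ in one coordinate $i$ and has $f(\omega')\ne f(\omega)$. Interpolate between the two successor configurations one process at a time. Two consecutive configurations in this sequence form a new critical pair.

The adversary realizes this pair by corrupting $i$. It sends each receiver the message of $i$ under $\omega$ or under $\omega'$, as required.

This construction defines a law $Q$ on the coins of all $R$ rounds, and it uses at most $2R+1\le t/2$ corruptions. In the final critical pair, exactly $\lfloor n/2\rfloor$ of the $n-1$ shared states have decided 1. So some honest processes have decided 1 and some have not, and the execution has not succeeded.

**The cost of imposing $Q$.** Give each process an independent *rank*, equal to $a\ge0$ with probability $2^{-a-1}$. In every round, inspect the coins in order of increasing rank, breaking ties by index. Apply Lemma 8 to this sequence of draws. For a process already corrupted by the construction above, the adversary simulates the honest sample itself.

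The law $Q$ does not depend on the ranks. The processes of rank at most $a$ form an initial segment of the order, and this segment omits each process independently with probability $2^{-a-1}$. Apply the chain rule and Lemma 13 in each round. Taking expectations over the ranks,
$$\mathbb E\sum_{i:\ \mathrm{rank}(i)\le a}K_i\le R\ln\Big(\frac83\,2^{a+1}\Big)\le R(a+2).$$

The expected number of processes of rank $a$ is $n2^{-a-1}$. By Cauchy–Schwarz, the expected number of further corruptions is at most
$$4\,\mathbb E\sum_i\sqrt{K_i}\le4\sqrt{nR}\sum_{a\ge0}\sqrt{\frac{a+2}{2^{a+1}}}\le20\sqrt{nR}<t/5.$$
With probability at least $3/5$ there are at most $t/2$ of them. The attack then stays within its budget and the protocol fails, a contradiction. ∎

### 5.3 The upper bound in Theorem 3

We use the committee protocol of [CC, DP] with a different committee size. Let $t\ge1$, $M=\lceil32t^2/n\rceil$ and $k=\lfloor n/M\rfloor$. If $k$ is below a suitable absolute constant, then $n=O(M)$ and the deterministic protocol [LSP] suffices. Otherwise fix $M$ disjoint committees of size $k\ge n/(2M)$, and use them cyclically, one per phase.

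Each process holds a bit $v$, initially its input. A phase has three rounds.

1. Broadcast $v$. Propose $b$ on receiving $n-t$ copies of $b$.
2. Broadcast the proposal, if there is one. Set $v=b$ on receiving $t+1$ proposals for $b$, and decide $b$ on receiving $n-t$.
3. The committee members broadcast fair signs. A process that did not set $v$ in round 2 sets it according to the sign of the sum it receives.

Since $n>3t$, all proposals made by uncorrupted processes in a phase are for the same bit $b$. If there are none, choose $b$ arbitrarily. If an honest process decides, all honest processes set $v=b$. If all honest bits agree at the start of a phase, everyone decides that bit. This gives agreement and validity.

Call a committee *spoiled* once at least $\sqrt k/2$ of its members are corrupted. At most $2t/\sqrt k\le M/2$ committees are ever spoiled.

Suppose the committee is unspoiled when round 3 begins, by which time $b$ is fixed. By the central limit theorem, with probability bounded below by a positive constant, the fresh signs sum to at least $\sqrt k$ in the direction of $b$. In that case, either the adversary spoils the committee in this round, or all honest processes end the phase holding $b$.

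So the expected number of phases with an unspoiled committee before agreement is $O(M)$. Such phases make up at least half of every cycle through the committees. The expected number of rounds is therefore $O(M)=O(1+t^2/n)$. ∎

## References

* [AC] H. Attiya, K. Censor. Tight bounds for asynchronous randomized consensus. *J. ACM*, 2008.
* [As] J. Aspnes. Lower bounds for distributed coin-flipping and randomized consensus. *J. ACM*, 1998.
* [AW] J. Aspnes, O. Waarts. Randomized consensus in expected $O(n\log^2n)$ operations per processor. *SIAM J. Comput.*, 1996.
* [BB] Z. Bar-Joseph, M. Ben-Or. A tight lower bound for randomized synchronous consensus. *PODC*, 1998.
* [Be] M. Ben-Or. Another advantage of free choice: completely asynchronous agreement protocols. *PODC*, 1983.
* [BH] M. Ben-Or, A. Hassidim. Fast quantum Byzantine agreement. *STOC*, 2005.
* [Br] G. Bracha. Asynchronous Byzantine agreement protocols. *Inform. and Comput.*, 1987.
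* [CC] B. Chor, B. Coan. A simple and efficient randomized Byzantine agreement algorithm. *IEEE Trans. Software Eng.*, 1985.
* [DKK+] I. Diakonikolas, G. Kamath, D. Kane, J. Li, A. Moitra, A. Stewart. Robust estimators in high dimensions without the computational intractability. *FOCS*, 2016.
* [DP] F. Dufoulon, G. Pandurangan. Improved Byzantine agreement under an adaptive adversary. arXiv:2506.04919, 2025.
* [Ef] Y. Efron. Settling the round complexity of Byzantine agreement against a full-information, adaptive adversary. arXiv:2607.14413, 2026.
* [HK] I. Haitner, Y. Karidi-Heller. A tight lower bound on adaptively secure full-information coin flip. *FOCS*, 2020.
* [HKO] M. Hajiaghayi, D. Kowalski, J. Olkowski. Fault-tolerant consensus in quantum networks. arXiv preprint, 2023.
* [HPZ] S.-E. Huang, S. Pettie, L. Zhu. Byzantine agreement with optimal resilience via statistical fraud detection. *J. ACM*, 2024.
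* [KDXL] D. Kane, I. Diakonikolas, H. Xiao, S. Liu. Online robust mean estimation. arXiv:2310.15932, 2023.
* [KS] V. King, J. Saia. Byzantine agreement in expected polynomial time. *J. ACM*, 2016; correction, 2018.
* [LSP] L. Lamport, R. Shostak, M. Pease. The Byzantine generals problem. *ACM TOPLAS*, 1982.
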